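\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\sh{\mathop{\rm sh}\nolimits}
\def\ch{\mathop{\rm ch}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
\def\End{\mathop{\rm End}\nolimits}
\def\rk{\mathop{\rm rk}\nolimits}
\def\e{{\rm e}}
\def\i{{\rm i}}
\def\d{\partial}
\def\ve{\varepsilon}
\def\C{{\mathbb C}}
\def\cA{{\cal A}}
\def\cC{{\cal C}}
\def\cE{{\cal E}}
\def\cF{{\cal F}}
\def\cK{{\cal K}}
\def\cM{{\cal M}}
\def\cN{{\cal N}}
\def\cU{{\cal U}}
\def\cV{{\cal V}}
\def\cZ{{\cal Z}}
\def\sa{{\sf a}}
\def\sfb{{\sf b}}
\def\sfp{{\sf p}}
\def\sT{{\sf T}}

\newtheorem{theorem}{Theorem}

\begin{document}

\title{Form factors in simply laced affine Toda theories, deformed $W$ algebras and quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the form factor axioms of the affine Toda field theories of types $A$, $D$ and $E$ for any number of particles of any species. A general solution has so far been established for the $A$ series only. Following an idea of Lashkevich and Pugai, we dress the deformed $W$ algebra by free bosons and pass to a point where the algebra itself is singular. The matrix elements of the dressed currents are equivariant $\chi_y$ genera of quiver varieties. We compute their leading singularities and obtain the kinematic and bound state equations, including those at the higher order poles. The solutions form families of the size of the Fock spaces of descendant operators. By means of screening operators we prove the reflection relations and the quantum equations of motion. The coefficient in the latter reproduces the exact vacuum energy.
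\end{abstract}

\section{Introduction}

A massive integrable field theory in two dimensions is specified by its factorized $S$ matrix. Its local operators are described by form factors, which must satisfy a system of functional equations~\cite{KW,Smirnov}. The equations link states with different numbers of particles, so that one operator requires an infinite sequence of compatible functions. The first few of them can often be found by hand. The existence of the whole sequence is a separate problem.

The affine Toda theories of the simply laced Lie algebras are the basic examples with diagonal scattering. Their $S$ matrices have been known since 1990~\cite{AFZ,BCDS,Dorey}. For the $A$ series the form factors of the exponential operators were found by Lukyanov~\cite{Luk} (see also~\cite{BK03}), and those of the descendants by Alekseev and Lashkevich~\cite{AL}, who also proved the reflection relations.

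Much less is known for the $D$ and $E$ series. Oota~\cite{Oota} determined the minimal form factors and the two-particle singularities. Pillin~\cite{Pillin} reduced the axioms to polynomial recursion equations. Frenkel and Reshetikhin~\cite{FR} proposed to obtain the form factors from the fundamental currents of deformed $W$ algebras, and Brazhnikov~\cite{Braz} used free fields to compute the lowest form factors in type~$D$. To our knowledge, no solution for all particle numbers has been constructed in type~$E$, and the axioms have not been proved for all species in type~$D$. There are two obstacles. The $S$ matrices have poles of high order, up to twelve for~$E_8$. Also, the fundamental currents are no longer short sums of exponentials, and some of them contain derivatives~\cite{Nek,KP}.

Here we solve the problem for all simply laced algebras at once. We start from two observations made by Lashkevich and Pugai~\cite{LP} in the sinh-Gordon model. First, the rational part of a form factor is a matrix element of deformed Virasoro currents at a singular value of a parameter, and it is made finite by an auxiliary boson of the kind introduced in~\cite{FKSW}. Hence one may prove identities at generic parameters and take the limit afterwards. Second, the screening operators relate the form factors of different operators.

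For a general algebra we combine these observations with Nekrasov's formula, which expresses the currents as integrals over Nakajima's quiver varieties~\cite{Nek,KP,Liu}. The poles of the form factors then come from the noncompact directions of these varieties, and their leading coefficients can be found without writing out the currents. The same graded quiver varieties govern the poles of $R$ matrices, as shown by Fujita~\cite{Fujita}. The link between $R$ matrices and Toda fusings goes back to~\cite{CP}.

The main results are Theorem~\ref{th:axioms}, which gives the solutions, and Theorem~\ref{th:phys}, which shows that they have the properties expected of the exponential operators and their descendants. All statements concern the bootstrap equations. We do not study the convergence of the form factor series.

Section~\ref{sec:axioms} fixes the notation and lists the axioms. In Section~\ref{sec:dressed} we define the solutions and show that the limit exists. Their leading singularities are computed in Section~\ref{sec:fusion} and compared with the axioms in Section~\ref{sec:residues}. Section~\ref{sec:screening} treats the screening operators. In Section~\ref{sec:phys} we apply them to the reflection relations and the equations of motion.

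\section{Affine Toda theories and form factor axioms}
\label{sec:axioms}

Fix a simple simply laced Lie algebra of rank $\ell$ and Coxeter number~$h$. Let $\alpha_i$ and $\varpi_i$ ($1\le i\le\ell$) be the simple roots and the fundamental weights, with $(\alpha_i,\alpha_i)=2$, and let $\rho=\sum\varpi_i$. The lowest root is $\alpha_0=-\sum_{i=1}^\ell n_i\alpha_i$, and we set $n_0=1$, so that $\sum_{i=0}^\ell n_i=h$. We write $i\sim j$ for adjacent nodes of the Dynkin diagram, $I$ for its adjacency matrix, and $\bar\imath$ for the node conjugate to~$i$. The action is
\begin{equation}
S[\varphi]=\int d^2x\,\biggl(\frac{(\d_\nu\varphi)^2}{8\pi}-\mu\sum_{j=0}^\ell\e^{b(\alpha_j,\varphi)}\biggr),\qquad b>0.
\label{action}
\end{equation}
We use the parameters
\begin{equation}
Q=b+b^{-1},\qquad B=2b/Q\in(0,2),\qquad\omega=\e^{\i\pi/h}.
\end{equation}

Define the deformed Cartan matrix and the symmetric integer matrices $m(k)$ by
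\begin{equation}
C(t)=t+t^{-1}-I,\qquad C(t)^{-1}=\sum_{k\ge1}m(k)t^k,\qquad m(-k)=-m(k).
\end{equation}
Then $m(1)=1$, and $m(k+1)+m(k-1)=Im(k)$ for all integers~$k$. Let $\Pi$ be the preprojective algebra of the diagram. It has no nonzero paths of length greater than $h-2$. For $1\le k\le h$ its paths of length $k-1$ from $i$ to $j$ span a space of dimension $m_{ij}(k)$~\cite{MOV}. We have
\begin{equation}
m_{ij}(k)\ge0\quad(0\le k\le h),\qquad m_{ij}(h-1)=-m_{ij}(h+1)=\delta_{\bar\imath j}.
\label{m-props}
\end{equation}

There is one particle for each node. The vector of masses $M=(M_i)$ spans the kernel of~$C(\omega)$. The $S$ matrix is~\cite{BCDS,Dorey,FKS}
\begin{equation}
S_{ij}(\theta)=\prod_{k=1}^{h-1}\left(\frac{(k-1)_\theta(k+1)_\theta}{(k-1+B)_\theta(k+1-B)_\theta}\right)^{m_{ij}(k)},
\qquad
(k)_\theta=\frac{\sh\frac12(\theta+\i\pi k/h)}{\sh\frac12(\theta-\i\pi k/h)}.
\end{equation}
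It satisfies $S_{ii}(0)=-1$ and $S_{\bar\imath j}(\i\pi-\theta)=S_{ij}(\theta)$. At $\theta=\i\pi k/h$, $0<k<h$, it has a pole of order $m_{ij}(k-1)+m_{ij}(k+1)$. A bound state in the direct channel, or a \emph{fusing}, occurs when
\begin{equation}
m_{ij}(k+1)=m_{ij}(k-1)-1.
\label{fusing}
\end{equation}
The species $f$ of the bound state and an integer $n$, $0<n<k$, are uniquely fixed by the bootstrap equation
\begin{equation}
S_{il}(\theta)S_{jl}(\theta+\i\pi k/h)=S_{fl}(\theta+\i\pi n/h)\quad\text{for all $l$.}
\label{bootstrap}
\end{equation}

The minimal form factors (see~\cite{Oota,FKS}) are the meromorphic functions given for $0<\mathop{\rm Im}\theta<2\pi$ by
\begin{equation}
\log R_{ij}(\theta)=-4\int_0^\infty\frac{d\tau}{\tau}\,
\frac{\sh\frac{\pi B\tau}{2h}\sh\frac{\pi(2-B)\tau}{2h}}{\sh\pi\tau}\,
\bigl(C(\e^{\pi\tau/h})^{-1}\bigr)_{ij}\ch(\pi+\i\theta)\tau.
\label{R-def}
\end{equation}
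They satisfy
\begin{equation}
R_{ij}(\theta)=S_{ij}(\theta)R_{ij}(-\theta)=R_{ij}(2\pi\i-\theta),
\label{R-props}
\end{equation}
tend to $1$ as $\mathop{\rm Re}\theta\to\pm\infty$, and are positive on the interval $(0,2\pi\i)$. The function $R_{ii}$ has a simple zero at the origin. We define $\cN_i=\cN_{\bar\imath}>0$ by $\cN_i^2=\i R'_{ii}(0)$.

We will need one more property. Let
\begin{equation}
g(z)=\frac{z+z^{-1}-yt-(yt)^{-1}}{z+z^{-1}-t-t^{-1}}=\frac1y\,\frac{(1-ytz)(1-yt/z)}{(1-tz)(1-t/z)}.
\label{g-def}
\end{equation}
Here $t$ and $y$ are independent parameters, whose \emph{physical values} are
\begin{equation}
t=\omega,\qquad y=\e^{-\i\pi B/h}.
\label{physical}
\end{equation}
At these values
\begin{equation}
R_{ij}(\theta+\i\pi/h)R_{ij}(\theta-\i\pi/h)=g(\e^\theta)^{-\delta_{ij}}\prod_{l\sim i}R_{lj}(\theta).
\label{R-shift}
\end{equation}
Indeed, this combination of shifts cancels the matrix $C^{-1}$ in~(\ref{R-def}). The remaining integral is evaluated by the formula $\int_0^\infty\frac{\ch\alpha\tau-1}{\tau\sh\pi\tau}\,d\tau=-\log\cos\frac\alpha2$.

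An operator is defined by a set of functions $F_{i_1\ldots i_N}(\theta_1,\ldots,\theta_N)$, $N\ge0$, subject to the following axioms.
\begin{itemize}
\item[(F1)] $F_{\ldots ij\ldots}(\ldots,\theta,\theta',\ldots)=S_{ij}(\theta-\theta')F_{\ldots ji\ldots}(\ldots,\theta',\theta,\ldots)$.
\item[(F2)] $F_{i_1i_2\ldots i_N}(\theta_1+2\pi\i,\theta_2,\ldots,\theta_N)=F_{i_2\ldots i_Ni_1}(\theta_2,\ldots,\theta_N,\theta_1)$.
\item[(F3)] The ratio $F/\prod_{r<s}R_{i_ri_s}(\theta_r-\theta_s)$ is a rational function of the variables $x_r=\e^{\theta_r}\in\C^*$. Its only poles are at $x_r=\omega^{\pm k}x_s$, $2\le k\le h$, and their orders do not exceed $m_{i_ri_s}(k-1)$.
\item[(F4)] As $\ve\to0$,
$$
F_{\bar\imath\,i\,i_1\ldots i_N}(\theta+\i\pi+\ve,\theta,\theta_1,\ldots,\theta_N)
=\frac\i\ve\Bigl(1-\prod_rS_{ii_r}(\theta-\theta_r)\Bigr)F_{i_1\ldots i_N}(\theta_1,\ldots,\theta_N)+O(1).
$$
\item[(F5)] For a fusing (\ref{fusing}), (\ref{bootstrap}) put $m=m_{ij}(k-1)$ and define $\Gamma>0$ by $S_{ij}(\i\pi k/h+\ve)\simeq\i\Gamma^2\ve^{1-2m}$. Then
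$$
F_{ji\ldots}(\theta+\i\pi k/h+\ve,\theta,\ldots)=\frac{\i^m\Gamma}{\ve^m}F_{f\ldots}(\theta+\i\pi n/h,\ldots)+O(\ve^{1-m}).
$$
\end{itemize}
For $m=1$ the last axiom is the usual bound state equation. The orders of the poles in (F3) and the condition on the leading coefficient for $m>1$ follow the treatment of higher poles in~\cite{DM,Oota,Pillin}.

\section{Dressed deformed $W$ algebra and its $t\to\omega$ limit}
\label{sec:dressed}

Let us first explain where our formula comes from. The deformed $W$ algebra~\cite{FR} is built of vertex operators whose contractions, in our parameters, are
\begin{equation}
\exp\Bigl(-\sum_{n\ge1}\frac{\eta_n}n\bigl(C(t^n)^{-1}\bigr)_{ij}z^n\Bigr),
\qquad
\eta_n=t^n+t^{-n}-(yt)^n-(yt)^{-n}.
\label{contraction}
\end{equation}
At $t=\omega$ the matrix $C(t^n)$ degenerates whenever $n$ is an exponent of the Lie algebra modulo~$h$. In rank one this is the singularity met in~\cite{LP}. As in that paper, we multiply each current by a vertex operator of an auxiliary boson with the inverse contraction. Products of the dressed currents are described by Nekrasov's formula~\cite{Nek,KP,Liu}. We take this formula as the definition of the matrix elements, so that no property of the operator algebra has to be assumed.

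We encode a set of particles $(i_r,x_r)$ by the spaces $W_i$ with the characters $W_i=\sum_{r:\,i_r=i}x_r$. Take spaces $V_i$ of dimensions~$d_i$. A \emph{representation} is a set of maps ${\sf x}_{ji}:V_i\to V_j$ ($i\sim j$), $\sa_i:W_i\to V_i$, $\sfb_i:V_i\to W_i$ such that
\begin{equation}
\sum_{j\sim i}\pm{\sf x}_{ij}{\sf x}_{ji}+\sa_i\sfb_i=0.
\label{moment}
\end{equation}
The signs are given by an orientation of the diagram. Without the last term these are the relations of~$\Pi$. A representation is \emph{stable} if $\ker\sfb$ contains no nonzero $\sf x$-invariant collection of subspaces. The quiver variety $\cM=\cM(d,W)$ is the set of stable representations modulo $\prod GL(V_i)$. The spaces $V_i$ define bundles $\cV_i$ on it. The torus $\sT$ with the coordinates $(t,x_1,\ldots,x_N)$ acts on~$\cM$, with $t$ multiplying all the maps by~$t^{-1}$.

We use the following standard facts~\cite{Nak}. The group $\prod GL(V_i)$ acts freely on the stable points, and the equations (\ref{moment}) are transversal there. The variety $\cM$ is smooth, symplectic, projective over the affine quotient, and nonempty for finitely many $d$ only. The class of its cotangent bundle is $\Omega(\cV,W)$, where
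\begin{equation}
\Omega(V,W)=t\sum_i(V_i\bar W_i+W_i\bar V_i)-t\sum_{i,j}C_{ij}(t)V_i\bar V_j,
\label{Omega-def}
\end{equation}
and the bar denotes the dual. Note that $\Omega=t^2\bar\Omega$. A point is fixed by a subtorus if and only if $V$ can be graded by the characters of the subtorus so that each of the maps multiplies the weights by~$t$.

Put $\cC=W-C(t)\cV$. Then
\begin{equation}
\Omega(\cV,W)=t\,WC(t)^{-1}\bar W-t\,\cC\,C(t)^{-1}\bar\cC,
\label{Omega-split}
\end{equation}
with summation over the nodes understood. The second term corresponds to the contractions~(\ref{contraction}), and the first one to the auxiliary bosons. Each of them is singular at $t=\omega$, but the difference is not.

Let $p_n$ be the $n$th power sum of the Chern roots in equivariant $K$ theory, and let $\Lambda_z=\sum_kz^k\Lambda^k$. Let $u$ be a character of the weight lattice, written $\beta\mapsto u^\beta$. For any polynomial $\Phi$ in the classes $p_n(\cV_i)$, $p_n(W_i)$ we define
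\begin{equation}
\langle\Phi\rangle_{W,u}=\sum_du^\beta y^{-\frac12\dim\cM}\chi\bigl(\cM(d,W),\Lambda_{-y}(T^*\cM)\otimes\Phi\bigr),
\qquad
\beta=\sum_i(\varpi_i\dim W_i-d_i\alpha_i),
\label{average}
\end{equation}
where $\chi$ is the $\sT$-equivariant Euler characteristic. We write $J_W(u)=\langle1\rangle_{W,u}$ and omit the subscripts when they are clear.

Let $\cA$ be the polynomial algebra in the symbols $c_{j,n}$, $1\le j\le\ell$, $n\ne0$. In (\ref{average}) we substitute $c_{j,n}=p_n(\cC_j)$. These insertions generalize those of~\cite{FL,AL}.

\begin{theorem}
\label{th:axioms}
The functions (\ref{average}) are regular at the physical point~(\ref{physical}). For every $u$ and every $\Phi\in\cA$ the functions
\begin{equation}
F_{i_1\ldots i_N}(\theta_1,\ldots,\theta_N)=\prod_r\cN_{i_r}\prod_{r<s}R_{i_ri_s}(\theta_r-\theta_s)\,\langle\Phi\rangle_{W,u},
\qquad x_r=\e^{\theta_r},
\label{F-def}
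\end{equation}
taken at this point, satisfy the axioms {\rm(F1)--(F5)}.
\end{theorem}

We begin the proof by locating the poles. Choose paths $\sfp$ that form a basis of~$\Pi$. The matrix elements of the maps $\sfb\sfp\sa$ define an equivariant morphism $\pi:\cM\to E$ to a vector space, for which
\begin{equation}
\Lambda_{-1}E^*=\prod_{r,s}\prod_{k=2}^h(1-t^kx_r/x_s)^{m_{i_ri_s}(k-1)}.
\label{denominator}
\end{equation}
This morphism is projective (cf.~\cite{Lusztig}). Indeed, suppose that $\pi$ vanishes at some point. By (\ref{moment}) and induction on the length, $\sfb\sfp\sa=0$ for all paths. Stability gives $\sa=0$. So $V$ is a $\Pi$-module, hence nilpotent, and the point lies over the origin of the affine quotient. The image of $\cM$ in the affine quotient is thus a closed cone whose homogeneous map to $E$ vanishes at the origin only. Such a map is finite.

The equivariant $K$ group of $E$ is the ring of Laurent polynomials on~$\sT$. For any class $\cK$ on $\cM$ we have
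\begin{equation}
\chi(\cM,\cK)=\pi_*\cK/\Lambda_{-1}E^*.
\label{pushforward}
\end{equation}
Therefore $\langle\Phi\rangle$ is a Laurent polynomial in $t,x_r,y,u$ divided by~(\ref{denominator}). The factors with $r=s$ are $1-t^k$ with $2\le k\le h$, and they do not vanish at the primitive $2h$th root of unity~$\omega$. This proves the regularity.

The function $\langle\Phi\rangle$ is symmetric in the pairs $(i_r,x_r)$, so (F1) and (F2) follow from~(\ref{R-props}). Formula (\ref{denominator}) also gives (F3), except at $x_r=-x_s$, where two of its factors merge. That point and the axioms (F4), (F5) are treated in the next two sections.

\section{Fusion of two particles}
\label{sec:fusion}

In this section $t$ and $y$ are generic. For a class $\Omega$ on a variety with a trivial torus action put
\begin{equation}
G(\Omega)=y^{-\frac12\rk\Omega}\,\Lambda_{-y}\Omega/\Lambda_{-1}\Omega^{\rm mov},
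\end{equation}
where $\Omega^{\rm mov}$ is the part with nontrivial weights. The function $G$ turns sums into products, and $G(tz+t/z)=g(z)$ if both weights are nontrivial. For two collections of characters we write $g(A,A')=\prod_l\prod_{z\in A_l}\prod_{z'\in A'_l}g(z/z')$.

Let $W=W^0+W'$, where $W^0$ consists of two particles $(i,x)$, $(j,x')$, and $W'$ of arbitrary other particles.

\begin{theorem}
\label{th:fusion}
Let $2\le k\le h$ and $m=m_{ij}(k-1)>0$. There is a collection of characters $V^0$, independent of~$W'$, with weights $xt^n$, $0<n<k$, that has the following properties at $x'=t^kx$.

{\rm(a)} $W^\perp=W^0-C(t)V^0$ is a set of particles $(l,xt^n)$ with $0<n<k$. For any two of them, $(l,xt^n)$ and $(l',xt^{n'})$ with $n<n'$, we have $m_{ll'}(n'-n-1)=0$. This set is empty if $k=h$, and consists of one particle if (\ref{fusing}) holds.

{\rm(b)} $\Omega^0=\Omega(V^0,W^0)$ is a sum of pairs $t^{1+n}+t^{1-n}$ with odd $n$, $0<n<k$. Exactly $m$ pairs have $n=1$.

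{\rm(c)} With $\gamma=G(\Omega^0)$, for every $\Phi\in\cA$ we have
\begin{equation}
\lim_{x'\to t^kx}(1-t^kx/x')^m\langle\Phi\rangle_{W^0+W',u}=\gamma\,g(V^0,W')\,\langle\Phi\rangle_{W^\perp+W',u}.
\label{fusion}
\end{equation}
\end{theorem}

We first reduce the limit to an integral over a compact variety. Let $\sT'\subset\sT$ be the subtorus $x'=t^kx$, and let $\cF\subset\cM$ and $E_0\subset E$ be its fixed loci. By (\ref{denominator}), $\dim E_0=m$. Take $e\in E_0$ generic, so that $e\ne0$ and the map $\cF\to E_0$ is smooth near the fiber $\cF_e$ for all~$d$. The localization theorem~\cite{Thomason} gives, on~$\sT'$,
$$
\pi_*\cK=\Lambda_{-1}(E/E_0)^*\cdot(\pi|_\cF)_*\bigl(\cK/\Lambda_{-1}\Omega^{\rm mov}\bigr).
$$
The torus acts trivially on the vector space~$E_0$, so the last factor can be computed by restriction to the point~$e$. Together with (\ref{pushforward}) this shows that the l.h.s.\ of (\ref{fusion}) equals
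\begin{equation}
\sum_du^\beta\chi\bigl(\cF_e,G(\Omega(\cV,W))\,\Phi\bigr).
\label{fiber-sum}
\end{equation}

Now we describe~$\cF_e$. The argument is a special case of the description of fibers by quiver Grassmannians~\cite{Lusztig,KS}. We give it in full because we need the tautological bundles.

Let $V\in\cF_e$. By stability every weight of $V$ has the form $zt^{-n}$, where $n\ge1$ and $z$ is a weight of~$W$. Hence $\sa$ vanishes on all lines of $W$ except $(i,x)$. Let $V^0\subset V$ be the subrepresentation generated by the image of~$\sa$. Its weights are $xt^n$, $0<n<k$, and $\sfb$ maps it to the line $(j,x')$. So $\sa\sfb=0$ on~$V^0$, and $V^0$ is a quotient of the projective $\Pi$-module generated at the node~$i$. The point $e$ is the linear form $\sfp\mapsto\sfb\sfp\sa$ on this module. By stability, $V^0$ is the quotient by the largest submodule on which $e$ vanishes. Thus $V^0$ depends on $e$ only. Conversely, this quotient is a stable representation and belongs to~$\cF_e$.

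The quotient $U=V/V^0$ is a graded $\Pi$-module. The extensions of a given $U$ by $V^0$ are classified by the middle cohomology $H(U)$ of the complex
\begin{equation}
\bigoplus_l\Hom(U_l,V^0_l)\to\bigoplus_l\Hom\Bigl(U_l,W_l\oplus\bigoplus_{l'\sim l}V^0_{l'}\Bigr)\to\bigoplus_l\Hom(U_l,V^0_l).
\label{complex}
\end{equation}
The maps in the three terms multiply the weights by $1$, $t$ and~$t^2$. The first arrow is a change of the splitting of~$V$, and the second one is the off-diagonal part of~(\ref{moment}).

If $U$ is simple, the first arrow is injective because $V^0$ is stable. The second one is surjective because $V^0$ is generated by the image of~$\sa$. Hence, for the simple module of weight $z/t$ at the node~$l$, the dimension of $H(U)$ is the coefficient of $z$ in $W^\perp_l+W'_l$. In particular, $W^\perp$ has nonnegative coefficients. The components of $V^0$ of weights $xt$ and $xt^{k-1}$ are lines at the nodes $i$ and $j$ respectively. So the weights $x$ and $xt^k$ cancel in~$W^\perp$, which proves the first statement of~(a).

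The terms of (\ref{complex}) are exact functors of~$U$. By induction on the length, the outer cohomologies vanish for all~$U$, and $H$ is exact. It follows that $H(U)=\Hom(U,Y)$ for an injective graded $\Pi$-module~$Y$. This module is determined by its socle, which has the character $t^{-1}(W^\perp+W')$.

An invariant subspace of $\ker\sfb$ meets $V^0$ trivially, so it embeds into~$U$. Therefore an extension is stable if and only if it splits over no simple submodule of~$U$, that is, if and only if the map $U\to Y$ is injective. Restricting the universal extension of $Y$ to submodules, we obtain a bijective morphism to $\cF_e$ from the projective variety of graded submodules of~$Y$, taken with its reduced structure. It is an isomorphism, since $\cF_e$ is smooth. Under this isomorphism $\cV=V^0+\cU$, where $\cU$ is the tautological submodule.

Let us prove~(b). For $W'=0$ the class $\Omega^0$ is the cotangent space at the point~$V^0$. This point is isolated in~$\cF_e$, so that $\cF$ has dimension $m$ there. Hence the weight $1$ occurs in $\Omega^0$ exactly $m$ times. By (\ref{Omega-def}) all the weights are $t^n$ with $2-k\le n\le k$, and $n$ is even because the diagram is bipartite. The symmetry $\Omega^0=t^2\bar\Omega^0$ now gives~(b).

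To finish the proof of~(a), expand the identity (\ref{Omega-split}) for $\Omega^0$ in powers of $t$ and take the constant term:
$$
m=m_{ij}(k-1)-\sum m_{ll'}(n'-n-1).
$$
The sum runs over the pairs of particles of $W^\perp$ with $n<n'$. By (\ref{m-props}) all its terms vanish. Next, define a symmetric bilinear form by
$$
\bigl((l,xt^n),(l',xt^{n'})\bigr)=m_{ll'}(n'-n+1)-m_{ll'}(n'-n-1).
$$
It equals $2\delta_{ll'}$ for $n=n'$. By the recursion for $m(k)$ the image of $C(t)$ lies in its kernel. We have just seen that it is nonnegative on any two particles of~$W^\perp$. Therefore
\begin{equation}
2\dim W^\perp\le(W^\perp,W^\perp)=(W^0,W^0)=4+2m_{ij}(k+1)-2m_{ij}(k-1).
\label{norm}
\end{equation}
The r.h.s.\ is $0$ for $k=h$ and $2$ for a fusing. This proves~(a).

Finally, let $\sT'$ act on the quiver varieties of $W^\perp+W'$. By (a) the corresponding space $E$ has no nonzero fixed vectors. So $\sa=0$ at all fixed points, and the argument above, with $V^0=0$, identifies the fixed locus with the same variety of submodules of~$Y$. By localization,
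$$
\langle\Phi\rangle_{W^\perp+W',u}=\sum u^\beta\chi\bigl(\cF_e,G(\Omega(\cU,W^\perp+W'))\,\Phi\bigr).
$$
The class $\cC=W-C\cV=W^\perp+W'-C\cU$ is the same here and in~(\ref{fiber-sum}). Hence so are $\Phi$ and~$\beta$. Moreover,
$$
\Omega(V^0+\cU,W)=\Omega^0+t(V^0\bar W'+W'\bar V^0)+\Omega(\cU,W^\perp+W').
$$
Applying $G$ to this identity, we obtain~(\ref{fusion}). Theorem~\ref{th:fusion} is proved.

\section{Kinematic and bound state poles}
\label{sec:residues}

We now return to the physical point and complete the proof of Theorem~\ref{th:axioms}. By (b), the constant $\gamma$ is a product of factors $g(\omega^n)>0$, $3\le n<h$, and of $m$ factors
$$
\frac{(1-y)(1-y\omega^2)}{y(1-\omega^2)}=2\i\,\frac{\sin\frac{\pi B}{2h}\sin\frac{\pi(2-B)}{2h}}{\sin\frac\pi h}.
$$
Hence $\gamma$ is finite and
\begin{equation}
\i^{-m}\gamma>0.
\label{gamma-sign}
\end{equation}

Assign the rapidity $\theta+\i\pi n/h$ to the weight~$xt^n$. For two collections of particles let $R_\ve(A,A')$ be the product of $R_{ll'}(\vartheta-\vartheta'+\ve)$ over all $(l,\vartheta)\in A$, $(l',\vartheta')\in A'$. Equation (\ref{R-shift}) takes the form
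$$
R_\ve(CA,A')=R_\ve(A,CA')=g(\e^\ve A,A')^{-1}.
$$
Since $W^0=W^\perp+CV^0$, it has two consequences. The first one is
\begin{equation}
R_0(W^0,W')\,g(V^0,W')=R_0(W^\perp,W').
\label{spectators}
\end{equation}
The same identity holds with the arguments of $R_0$ interchanged. The ratio of the two identities shows that, for a fusing, the particle $W^\perp$ satisfies~(\ref{bootstrap}). So it is the bound state $(f,xt^n)$.

For the second consequence we write $\Omega^0=t(V^0\bar W^0+W^\perp\bar V^0)$ and obtain
$$
\frac{R_\ve(W^\perp,W^\perp)}{R_\ve(W^0,W^0)}
=\prod_{z\in\Omega^0}g(\e^\ve z/t)
=\prod_{z\in\Omega^0}\frac{(1-yz\e^\ve)(1-yz\e^{-\ve})}{y(1-z\e^\ve)(1-z\e^{-\ve})}
\simeq\frac{\gamma^2}{(-\ve^2)^m}.
$$
Here we used (\ref{g-def}) and the symmetry $z\to t^2/z$ of~$\Omega^0$. On the other hand, by (\ref{R-props}) and the definition of~$\cN_i$,
$$
R_\ve(W^0,W^0)\simeq-\ve^2\cN_i^2\cN_j^2\,\frac{R_{ij}(\i\pi k/h)^2}{S_{ij}(\i\pi k/h-\ve)}.
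$$
Thus the constant $\hat\gamma=\cN_i\cN_jR_{ij}(\i\pi k/h)\gamma$ satisfies
\begin{equation}
\hat\gamma^2=\lim_{\ve\to0}(-\ve^2)^{m-1}S_{ij}(\i\pi k/h-\ve)R_\ve(W^\perp,W^\perp).
\label{gamma-square}
\end{equation}

Consider a fusing. Since $k<h$, no other factor of (\ref{denominator}) vanishes identically on the divisor $x'=\omega^kx$ at $t=\omega$. So (\ref{fusion}) holds at the physical point. Put $x'=\omega^kx\e^\ve$. By (\ref{spectators}), the leading term of the l.h.s.\ of (F5) is $\ve^{-m}\hat\gamma\cN_f^{-1}F_{f\ldots}$. In (\ref{gamma-square}) we have $R_\ve(W^\perp,W^\perp)\simeq-\i\cN_f^2\ve$, whence $\hat\gamma^2=(-1)^m\Gamma^2\cN_f^2$. Together with (\ref{gamma-sign}) this gives $\hat\gamma=\i^m\Gamma\cN_f$, which is~(F5).

Now let $k=h$, $j=\bar\imath$. Here $m=1$, $W^\perp=0$ and $S_{i\bar\imath}(\i\pi)=-1$, so that $\hat\gamma=\i$. For $t$ near $\omega$ there are two simple poles, $x'=t^hx$ and $x=t^hx'$, which collide in the limit. Theorem~\ref{th:fusion} applies to both. Marking the data of the second pole by a tilde, we have
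$$
\langle\Phi\rangle_{W^0+W'}=\biggl(\frac{\gamma\,g(V^0,W')}{1-t^hx/x'}+\frac{\tilde\gamma\,g(\tilde V^0,W')}{1-t^hx'/x}\biggr)\langle\Phi\rangle_{W'}+\cdots.
$$
The omitted term has no pole along either divisor. Hence it is holomorphic near $t=\omega$, $x'=-x$ for generic positions of the other particles. The pole therefore stays simple in the limit, and (F3) is proved.

At $t=\omega$ we have $\tilde\gamma=\gamma$, because both constants give $\hat\gamma=\i$. For $x'=-x\e^\ve$ the two denominators behave as $\ve$ and~$-\ve$. By (\ref{spectators}), (\ref{R-props}) and the crossing symmetry,
$$
\frac{g(\tilde V^0,W')}{g(V^0,W')}=\prod_r\frac{R_{\bar\imath i_r}(\theta-\theta_r+\i\pi)}{R_{\bar\imath i_r}(\theta-\theta_r-\i\pi)}=\prod_rS_{ii_r}(\theta-\theta_r).
$$
Using (\ref{spectators}) once more, we obtain~(F4). This completes the proof of Theorem~\ref{th:axioms}.

\textbf{Remark 1.} Theorem~\ref{th:fusion} also covers the poles of the $S$ matrix of even order. There the r.h.s.\ of (\ref{norm}) is~$4$, so $W^\perp$ consists of two particles. The leading coefficient is then a form factor in which the pair is replaced by another pair, as the on-shell diagrams of~\cite{DM,Oota} suggest.

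\section{Screening operators and reflections}
\label{sec:screening}

Let $t$ and $y$ be generic again. We need the insertions of the first level only:
$$
c_j=p_1(\cC_j),\qquad\bar c_j=p_{-1}(\cC_j),\qquad v_j=p_1(\cV_j),\qquad\bar v_j=p_{-1}(\cV_j).
$$
We put $\eta=\eta_1$, so that $g(z)=g(1/z)=1+\eta z+O(z^2)$.

\subsection{Rank one}

For the diagram $A_1$ the quiver varieties are the cotangent bundles of Grassmannians. The fixed points are labeled by the subsets $X$ of the set of particles, and $V=t^{-1}\sum_{r\in X}x_r$. With $\zeta=u^{\varpi_1}$ we have
\begin{equation}
\langle\Phi\rangle_\zeta=\sum_X\zeta^{N-2|X|}\,\Phi|_X\prod_{r\in X,\,s\notin X}g\Bigl(\frac{x_r}{tx_s}\Bigr).
\label{rank-one}
\end{equation}
The screening current at a point $z$ acts on this sum in two ways. It multiplies the term $X$ by
$$
\psi(z)=\prod_{s\notin X}\frac{z-x_s/y}{z-x_s}\prod_{r\in X}\frac{z-x_r/t^2}{z-x_r/(yt^2)},
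$$
and it replaces $\Phi$ by the function $\Phi(z)$ obtained by the shifts $p_k(V)\to p_k(V)+(z/t)^k/(1-(yt^2)^{-k})$. The commutativity of the screening operator with the currents~\cite{LP} amounts to the following statement:
\begin{equation}
\text{if $\zeta^2=y(yt^2)^{-n}$, the expansions of $\langle z^n\psi(z)\Phi(z)\rangle_\zeta$ at $0$ and $\infty$ have equal constant terms.}
\label{screening}
\end{equation}
To prove it, take a particle $q\notin X$. Compare the residue with respect to $dz/z$ of the term $X$ at $z=x_q$ with that of the term $X\cup\{q\}$ at $z=x_q/(yt^2)$. The values of $\Phi(z)$ coincide. In both terms the factors that connect $q$ with the other particles multiply to
$$
\prod_{r\in X}\frac{x_q-yx_r}{x_q-x_r}\prod_{s\notin X\cup\{q\}}\frac{x_q-x_s/y}{x_q-x_s}.
$$
The ratio of the second residue to the first one is then $-y\zeta^{-2}(yt^2)^{-n}=-1$. So the residues on $\C^*$ cancel in pairs, which proves~(\ref{screening}).

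The expansions of $\psi$ at $\infty$ and at $0$ are $1+(1-y^{-1})c/z+\cdots$ and $y^{2|X|-N}(1+(1-y)\bar cz+\cdots)$. Take $n=1$ with $\Phi=1,\bar v$. Then take $n=-1$ with $\Phi=1,v$ and rename $\zeta/y$ as~$\zeta$. We obtain
\begin{equation}
\begin{aligned}
\langle c\rangle_\zeta&=0,&\qquad\eta\langle c\bar v\rangle_\zeta&=J(\zeta/y)-J(\zeta),&\qquad&\text{if $\zeta^2=t^{-2}$,}\\
\langle\bar c\rangle_\zeta&=0,&\eta\langle v\bar c\rangle_\zeta&=J(\zeta y)-J(\zeta),&&\text{if $\zeta^2=t^2$.}
\end{aligned}
\label{res-one}
\end{equation}

We also need the reflection identities
\begin{equation}
J(1/\zeta)=J(\zeta),\quad
\langle c\rangle_{1/\zeta}=\varrho\langle c\rangle_\zeta,\quad
\langle\bar c\rangle_{1/\zeta}=\varrho^{-1}\langle\bar c\rangle_\zeta,\quad
\langle c\bar c\rangle_{1/\zeta}=\langle c\bar c\rangle_\zeta,\qquad
\varrho=\frac{\zeta^2-t^2}{1-t^2\zeta^2}.
\label{refl-one}
\end{equation}
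The first of them is Ruijsenaars' identity~\cite{Ruij}. It follows by induction on~$N$: by (\ref{fusion}) the difference of the two sides has no poles in~$x_1$, and by (\ref{rank-one}) it vanishes as $x_1\to0,\infty$. For the others we add particles at $z\to\infty$ and $z'\to0$, as in~\cite{FL}. The coefficients of $1/z$ and $z'$ in $J$ are the averages of
$$
\frac\eta{t+t^{-1}}\bigl((\zeta+\zeta^{-1})p_1(W)-(\zeta-t^2\zeta^{-1})c\bigr),
\qquad
\frac\eta{t+t^{-1}}\bigl((\zeta+\zeta^{-1})p_{-1}(W)-(\zeta-t^{-2}\zeta^{-1})\bar c\bigr).
$$
If both particles are added, the coefficient of $z'/z$ is the average of the product of these expressions plus $\eta(t+t^{-1})J$. All three coefficients are invariant under $\zeta\to1/\zeta$, and (\ref{refl-one}) follows.

\subsection{Reduction to rank one}

Let us show that these identities hold at every node $j$ of any diagram. Fix the dimensions $d_l$, $l\ne j$, and put $\tilde W=W_j\oplus\bigoplus_{l\sim j}V_l$. The maps at the node $j$ combine into $\tilde\sa:\tilde W\to V_j$ and $\tilde\sfb:V_j\to\tilde W$ with $\tilde\sa\tilde\sfb=0$. A representation is stable if and only if two conditions hold:
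\begin{itemize}
\item[(i)] the map $\tilde\sfb$ is injective;
\item[(ii)] there is no nonzero collection of subspaces $V'_l\subset\ker\sfb_l$, $l\ne j$, that is preserved by the maps $\sf x$ not adjacent to $j$ and such that $\tilde\sfb\tilde\sa$ preserves $\bigoplus_{l\sim j}V'_l$.
\end{itemize}
Indeed, a collection as in (ii) extends to an invariant one by $V'_j=\tilde\sa(\bigoplus_{l\sim j}V'_l)$. Conversely, under (i) a nonzero invariant collection in $\ker\sfb$ cannot be concentrated at~$j$.

Consider the maps not adjacent to $j$ together with an arbitrary element of $\End\tilde W$ in place of $\tilde\sfb\tilde\sa$. Impose (ii) and no equations, and let $\cZ$ be the quotient by $\prod_{l\ne j}GL(V_l)$. This is a framed quiver moduli space. It is smooth and projective over a cone positively graded by~$t$, so that $\chi(\cZ,\cdot)$ is defined as a Laurent series in~$t$. It does not depend on~$d_j$.

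Let $\tilde\cZ\to\cZ$ be obtained by flat base change from the rank one morphism $\pi:T^*{\rm Gr}(d_j,\tilde W)\to\End\tilde W$. The variety $\cM$ is cut out transversally in $\tilde\cZ$ by the equations (\ref{moment}) at the nodes $l\ne j$. These equations form a section of a bundle pulled back from~$\cZ$. Further, $\Omega(\cV,W)$ is the sum of the rank one class $\Omega(\cV_j,\tilde W)$ and of a class pulled back from~$\cZ$, whose $\Lambda_{-y}$ we expand in powers of~$y$. Lastly, $u^\beta=\zeta^{(\beta,\alpha_j)}$ with $\zeta^2=u^{\alpha_j}$, up to a factor independent of~$d_j$.

Now use the Koszul resolution of $\cM$ in $\tilde\cZ$ and push forward to~$\cZ$. The sum over $d_j$ in (\ref{average}) becomes $\chi(\cZ,\cdot)$ of a fixed class times the numerator (\ref{pushforward}) of the rank one average, evaluated on the bundle~$\tilde W$. Hence every linear identity between rank one averages remains true. It may also be multiplied by any insertion that does not contain~$\cV_j$.

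Let $uz^\alpha$ denote the character $\beta\mapsto u^\beta z^{(\alpha,\beta)}$. The combinations $c_l+C_{lj}v_j$ and $\bar c_l+C_{lj}\bar v_j$ do not contain~$\cV_j$. So (\ref{res-one}) gives, for all~$l$,
\begin{align}
\langle c_j\rangle_u&=0,&\eta\langle c_j\bar c_l\rangle_u&=-C_{jl}\bigl(J(uy^{-\alpha_j})-J(u)\bigr),&&\text{if $u^{\alpha_j}=t^{-2}$,}
\label{res-left}\\
\langle\bar c_j\rangle_u&=0,&\eta\langle c_l\bar c_j\rangle_u&=-C_{lj}\bigl(J(uy^{\alpha_j})-J(u)\bigr),&&\text{if $u^{\alpha_j}=t^2$.}
\label{res-right}
\end{align}
These are the first level resonance identities.

Let ${\sf s}_j$ be the simple reflection. Define a linear map ${\sf r}_j$ of the span of the symbols $1,c_1,\ldots,c_\ell$ as follows. It multiplies $c_j$ by~$\varrho$, taken at $\zeta^2=u^{\alpha_j}$, and fixes $1$ and all $c_l-c_jC_{lj}/C_{jj}$. Define $\bar{\sf r}_j$ on the span of $1,\bar c_1,\ldots,\bar c_\ell$ in the same way with~$\varrho^{-1}$. Then (\ref{refl-one}) gives, for $\xi$ and $\bar\xi$ in these spans,
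\begin{equation}
\langle\xi\bar\xi\rangle_{{\sf s}_ju}=\langle({\sf r}_j\xi)(\bar{\sf r}_j\bar\xi)\rangle_u.
\label{refl}
\end{equation}
Note that the maps ${\sf r}_j$, $\bar{\sf r}_j$ preserve the pairing $[c_l,\bar c_{l'}]=C_{ll'}$.

\section{Identification of the operators}
\label{sec:phys}

From now on $t=\omega$ and $C=C(\omega)$. Since $CM=0$, the insertions
\begin{equation}
P=\sum_jM_jc_j=\sum_rM_{i_r}\e^{\theta_r},\qquad
\bar P=\sum_jM_j\bar c_j=\sum_rM_{i_r}\e^{-\theta_r}
\label{momentum}
\end{equation}
are scalars. They are the light-cone components of the total momentum. For a vector $a$ let $F^a$ be the solution (\ref{F-def}) with $\Phi=1$ and $u=u_a$, where
\begin{equation}
u_a^\beta=\exp\frac{2\pi\i}{hQ}(a-Q\rho,\beta).
\end{equation}
We interpret $F^a$ as the form factors of $\e^{(a,\varphi)}/\langle\e^{(a,\varphi)}\rangle$, and $F^\varphi=\nabla_aF^a|_{a=0}$ as those of $\varphi-\langle\varphi\rangle$. The following theorem justifies this interpretation.

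\begin{theorem}
\label{th:phys}
{\rm(a)} The functions $F^a$ have the cluster property: if a part of the rapidities is shifted to $\pm\infty$, then $F^a$ tends to the product of the functions $F^a$ of the two parts.

{\rm(b)} $F^a=F^{a'}$ whenever $a-Q\rho$ and $a'-Q\rho$ lie in one orbit of the Weyl group. The solution $F^0$ is the unit operator.

{\rm(c)} For generic $a$, different elements $\Phi\in\cA$ give different solutions (\ref{F-def}) with $u=u_a$.

{\rm(d)} For any set of particles
\begin{equation}
P\bar P\,F^\varphi=\frac{4\pi\cE}{hQ}\sum_{j=0}^\ell n_j\alpha_jF^{b\alpha_j},
\qquad
\cE=\frac{\sin\frac\pi h\,\sum_iM_i^2}{8h\sin\frac{\pi B}{2h}\sin\frac{\pi(2-B)}{2h}}.
\label{eom}
\end{equation}
\end{theorem}

\subsection{Cluster property, reflection relations and counting}

Let $W=W'+W''$. The fixed locus of $\sT$ is projective and is the product of the fixed loci for $W'$ and~$W''$. The mixed terms of (\ref{Omega-def}) have the form $t(\Xi+\bar\Xi)$, where $\Xi$ is homogeneous of degree one under the rescaling of~$W'$. In the localization formula they give the product of $g(z)^{\pm1}$ over the Chern roots of~$\Xi$. This product tends to $1$ in both limits, and so do the functions~$R_{ij}$. This proves~(a).

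The first statement of (b) is the case $\xi=\bar\xi=1$ of~(\ref{refl}). It is the reflection relation expected from~\cite{AFKRY}. Next, we have
\begin{equation}
u_0^{\alpha_j}=\omega^{-2},\qquad u_{b\alpha_j}=u_0y^{-\alpha_j},\qquad j=0,1,\ldots,\ell.
\label{u0}
\end{equation}
So (\ref{res-left}) gives $\langle c_j\rangle_{u_0}=0$ for all $j\ge1$. By (\ref{momentum}), $PJ(u_0)=0$, and hence
\begin{equation}
J_W(u_0)=0\quad\text{if $N>0$.}
\label{unit}
\end{equation}
This proves~(b).

As an example, take the node $i$ of a $D$ or $E$ diagram for which $\varpi_i$ is the highest root. For $E_8$ it corresponds to the lightest particle. The only dominant weight below $\varpi_i$ is zero. Thus (b) determines the one-particle form factor:
$$
F^a_i=\cN_i\sum_{\text{roots }\alpha}(u_a^\alpha-u_0^\alpha).
$$

To prove~(c), note that the term $d=0$ of (\ref{average}) is $\Phi$ evaluated at $c_{j,n}=p_n(W_j)$. It is the leading term as all $u^{\alpha_j}\to\infty$, $j\ge1$. Any finite set of these power sums is algebraically independent when the number of particles is large. So each finite-dimensional subspace of $\cA$ is mapped injectively for $u$ off a hypersurface, and (c) holds off countably many hypersurfaces. If $\Phi$ is homogeneous with respect to $\deg c_{j,n}=n$, its degree is the Lorentz spin of the solution. Thus the solutions are counted by the Fock space of the descendants of $\e^{(a,\varphi)}$, with $c_{j,n}$ and $c_{j,-n}$ in the roles of the components of $\d^n\varphi$ and~$\bar\d^n\varphi$.

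\subsection{Equations of motion}

For $\ell=1$ equation (\ref{eom}) is known~\cite{BK02,FL,LP}. The proof in~\cite{LP} uses the symmetry $\varphi\to-\varphi$, which has no analog for a general diagram. Instead, we use the reflections to obtain a resonance identity for the root~$\alpha_0$, and compare it with the other $\ell$ identities near~$u_0$.

Let $\ell\ge2$ and $N>0$; the case $N=0$ is trivial. We keep $y$ as a free parameter. Put $u^\beta=u_0^\beta\e^{(\lambda,\beta)}$ with small $\lambda$, and for $j=0,\ldots,\ell$ define
$$
\lambda_j=(\alpha_j,\lambda),\qquad H_j=\{\lambda_j=0\},\qquad\Delta_j=\eta^{-1}\bigl(J(uy^{-\alpha_j})-J(u)\bigr).
$$
By (\ref{res-left}) and (\ref{u0}),
\begin{equation}
\langle c_j\bar c_l\rangle=-C_{jl}\Delta_j\quad\text{on $H_j$, $j\ge1$;}
\qquad
P\langle\bar c_l\rangle=-\sum_{j\ge1}M_jC_{jl}\Delta_j\quad\text{at $\lambda=0$.}
\label{on-Hj}
\end{equation}

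We need a nondegeneracy property of the one-particle states. The function $J_i(u)$ of one particle of species $i$ is Weyl invariant and has the highest term~$u^{\varpi_i}$. Hence the Jacobian of $J_1,\ldots,J_\ell$ is the Weyl denominator, which does not vanish at~$u_0$. Since $\eta\simeq-(\omega-\omega^{-1})\log y$ near $y=1$, on this state we have
\begin{equation}
\Delta_j|_{\lambda=0}\to(\omega-\omega^{-1})^{-1}\d_{\alpha_j}J_i\quad\text{as $y\to1$.}
\label{classical}
\end{equation}
Let $y\ne1$ be close to~$1$. Regard $\Delta_j|_{\lambda=0}$ as vectors indexed by the one-particle states. Then $\Delta_1,\ldots,\Delta_\ell$ are linearly independent, and each of them differs from~$\Delta_0$.

Now we construct the missing identity. We claim that near the origin of $H_0$ there is a holomorphic vector $\nu(\lambda)$ with $\nu(0)=M$, independent of $y$ and of the particles, such that $\bar\nu=\sum_l\nu_l\bar c_l$ satisfies
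\begin{equation}
\langle\bar\nu\rangle=0,\qquad\langle c_j\bar\nu\rangle=-(C\nu)_j\Delta_0\quad\text{on $H_0$.}
\label{on-H0}
\end{equation}
On $H_0$ we have $u^{-\alpha_0}=t^2$. The highest root $-\alpha_0$ can be carried to a simple root by simple reflections, each of which lowers its height. None of them is the reflection in the current image of~$\alpha_0$. So at a generic point of $H_0$ all the factors $\varrho$ along this chain are finite and nonzero. At the end of the chain (\ref{res-right}) applies. Transport it back by~(\ref{refl}), which preserves the pairing~$C$. We obtain (\ref{on-H0}) at generic points of~$H_0$, with some $\nu\ne0$ independent of $y$ and of the particles.

To control $\nu$ at the origin, consider the $\ell\times\ell$ matrix of the averages $\langle\bar c_l\rangle$ over the one-particle states. It is degenerate on~$H_0$. By (\ref{on-Hj}) and the independence of $\Delta_1,\ldots,\Delta_\ell$, its kernel at $\lambda=0$ is $\ker C=\C M$. So near the origin of $H_0$ the kernel is a line depending holomorphically on~$\lambda$, and at generic points it is spanned by~$\nu$. Normalizing $\nu$ by $\nu_1=M_1$, we get the claim.

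Extend $\nu$ holomorphically off $H_0$, independently of~$y$, and put $\sigma=C\nu$. On $H_j\cap H_0$ equations (\ref{on-Hj}) and (\ref{on-H0}) give $\sigma_j(\Delta_j-\Delta_0)=0$. Hence $\sigma_j$ vanishes there, and
$$
\sigma_j=K_j\lambda_j+K'_j\lambda_0+O(\lambda^2),\qquad j\ge1.
$$
We have $\sum_jM_j\sigma_j=0$ and $\lambda_0=-\sum_{j\ge1}n_j\lambda_j$. It follows that $M_jK_j=Kn_j$ with a single constant~$K$, which is independent of~$y$.

Let us compute the term of $P\langle\bar\nu\rangle$ linear in $\lambda$ in two ways. The function $\langle c_j\bar\nu\rangle$ equals $-\sigma_j\Delta_j$ on $H_j$ and $-\sigma_j\Delta_0$ on~$H_0$. A linear form is determined by its restrictions to two distinct hyperplanes. Summing over $j$ with the weights~$M_j$, we find
$$
P\langle\bar\nu\rangle=-\sum_{j\ge1}M_j(K_j\lambda_j\Delta_0+K'_j\lambda_0\Delta_j)+O(\lambda^2).
$$
On the other hand, $\bar\nu=\bar P+\sum_l(\nu_l-M_l)\bar c_l$, so that (\ref{unit}) and (\ref{on-Hj}) give
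$$
P\langle\bar\nu\rangle=P\bar P\,\d_\lambda J-\sum_{j\ge1}M_j(K_j\lambda_j+K'_j\lambda_0)\Delta_j+O(\lambda^2).
$$
Here $\d_\lambda J$ and $\Delta_j$ are taken at the origin. Comparing the two expressions, we obtain
\begin{equation}
P\bar P\,\d_\lambda J=K\sum_{j\ge1}n_j\lambda_j(\Delta_j-\Delta_0)=\frac K\eta\sum_{j=0}^\ell n_j\lambda_jJ(u_0y^{-\alpha_j}).
\label{eom-J}
\end{equation}
Both sides are rational in~$y$, so this identity holds at the physical point as well.

It remains to find~$K$. Apply (\ref{eom-J}) to the one-particle states and let $y\to1$. By (\ref{classical}), the gradients of $J_1,\ldots,J_\ell$ form a basis of eigenvectors of the operator $K(\omega-\omega^{-1})^{-1}\sum_{j=0}^\ell n_j\alpha_j\otimes\alpha_j$, with the eigenvalues~$M_i^2$. Taking the trace, we get
$$
K=\frac{\omega-\omega^{-1}}{2h}\sum_iM_i^2.
$$
At the physical point $\eta=-4\sin\frac{\pi B}{2h}\sin\frac{\pi(2-B)}{2h}$, so that $K/\eta=-2\i\cE$. Since $u=u_a$ corresponds to $\lambda=2\pi\i a/(hQ)$, equation (\ref{eom-J}) becomes~(\ref{eom}). Theorem~\ref{th:phys} is proved.

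\textbf{Remark 2.} The Euler--Lagrange equation of the action (\ref{action}) is $-\d_\nu\d^\nu\varphi=4\pi\mu b\sum_j\alpha_j\e^{b(\alpha_j,\varphi)}$. It coincides with (\ref{eom}) if
$$
\mu\langle\e^{b(\alpha_j,\varphi)}\rangle=\frac{n_j\cE}{h(1+b^2)}.
$$
The vacuum energy density scales as $\mu^{1/(1+b^2)}$, so this relation says that it equals~$\cE$. This is the value found from the thermodynamic Bethe ansatz by Destri and de~Vega~\cite{DdV}. It was not used in the derivation.

\section{Conclusion}

We have constructed solutions to the form factor axioms for all simply laced affine Toda theories. Their rational parts are $\chi_y$ genera of quiver varieties at the root of unity $t=\e^{\i\pi/h}$, and the coupling constant enters through~$y$. The orders of the poles are numbers of paths in the preprojective algebra, and the bound states correspond to generic fibers of the map~$\pi$. The screening operators reduce to rank one and yield the unit operator and the equations of motion.

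Several questions remain. We have not shown that our solutions exhaust the local operators, nor have we matched the individual elements of $\cA$ with the Lagrangian descendants. Our proofs also rely on the smoothness of the quiver varieties, and we do not know how to extend them to the dual pairs of non-simply laced theories.

\begin{thebibliography}{99}
\raggedright

\bibitem{KW} M.~Karowski and P.~Weisz, Nucl.\ Phys.\ B139 (1978) 455.

\bibitem{Smirnov} F.~A.~Smirnov, {\it Form factors in completely integrable models of quantum field theory}, World Scientific, 1992.

\bibitem{AFZ} A.~E.~Arinshtein, V.~A.~Fateev and A.~B.~Zamolodchikov, Phys.\ Lett.\ B87 (1979) 389.

\bibitem{BCDS} H.~W.~Braden, E.~Corrigan, P.~E.~Dorey and R.~Sasaki, Nucl.\ Phys.\ B338 (1990) 689.

\bibitem{Dorey} P.~Dorey, {\it Root systems and purely elastic $S$-matrices}, Nucl.\ Phys.\ B358 (1991) 654.

\bibitem{Luk} S.~Lukyanov, {\it Form-factors of exponential fields in the affine $A^{(1)}_{N-1}$ Toda model}, hep-th/9704213.

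\bibitem{BK03} H.~Babujian and M.~Karowski, {\it Exact form factors for the scaling $Z_N$-Ising and the affine $A_{N-1}$-Toda quantum field theories}, hep-th/0309018.

\bibitem{AL} O.~Alekseev and M.~Lashkevich, {\it Form factors of descendant operators: $A^{(1)}_{L-1}$ affine Toda theory}, arXiv:0912.5225.

\bibitem{Oota} T.~Oota, {\it Functional equations of form factors for diagonal scattering theories}, hep-th/9510171.

\bibitem{Pillin} M.~Pillin, {\it Form factors in $D^{(1)}_n$ affine Toda field theories}, hep-th/9612133; {\it Polynomial recursion equations in form factors of ADE Toda field theories}, hep-th/9705142.

\bibitem{FR} E.~Frenkel and N.~Reshetikhin, {\it Deformations of $W$-algebras associated to simple Lie algebras}, q-alg/9708006.

\bibitem{Braz} V.~Brazhnikov, {\it Wave function renormalization constants and one-particle form factors in $D^{(1)}_l$ Toda field theories}, hep-th/9809074.

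\bibitem{Nek} N.~Nekrasov, {\it BPS/CFT correspondence: non-perturbative Dyson--Schwinger equations and $qq$-characters}, arXiv:1512.05388.

\bibitem{KP} T.~Kimura and V.~Pestun, {\it Quiver $W$-algebras}, arXiv:1512.08533.

\bibitem{LP} M.~Lashkevich and Y.~Pugai, {\it Form factors in sinh- and sine-Gordon models, deformed Virasoro algebra, Macdonald polynomials and resonance identities}, Nucl.\ Phys.\ B877 (2013) 538.

\bibitem{FKSW} B.~Feigin, T.~Kojima, J.~Shiraishi and H.~Watanabe, arXiv:0705.0427.

\bibitem{Liu} H.~Liu, {\it A representation-theoretic approach to $qq$-characters}, arXiv:2203.07072.

\bibitem{Fujita} R.~Fujita, {\it Graded quiver varieties and singularities of normalized $R$-matrices for fundamental modules}, Selecta Math.\ 28 (2022) 2.

\bibitem{CP} V.~Chari and A.~Pressley, {\it Yangians, integrable quantum systems and Dorey's rule}, Commun.\ Math.\ Phys.\ 181 (1996) 265.

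\bibitem{MOV} A.~Malkin, V.~Ostrik and M.~Vybornov, {\it Quiver varieties and Lusztig's algebra}, Adv.\ Math.\ 203 (2006) 514.

\bibitem{FKS} A.~Fring, C.~Korff and B.~J.~Schulz, Nucl.\ Phys.\ B567 (2000) 409.

\bibitem{DM} G.~Delfino and G.~Mussardo, Nucl.\ Phys.\ B455 (1995) 724.

\bibitem{Nak} H.~Nakajima, Duke Math.\ J.\ 91 (1998) 515; J.\ Amer.\ Math.\ Soc.\ 14 (2001) 145.

\bibitem{FL} B.~Feigin and M.~Lashkevich, J.\ Phys.\ A42 (2009) 304014.

\bibitem{Lusztig} G.~Lusztig, {\it On quiver varieties}, Adv.\ Math.\ 136 (1998) 141.

\bibitem{Thomason} R.~W.~Thomason, Duke Math.\ J.\ 68 (1992) 447.

\bibitem{KS} B.~Keller and S.~Scherotzke, {\it Graded quiver varieties and derived categories}, J.\ reine angew.\ Math.\ 713 (2016) 85.

\bibitem{Ruij} S.~N.~M.~Ruijsenaars, Commun.\ Math.\ Phys.\ 110 (1987) 191.

\bibitem{AFKRY} C.~Ahn, V.~A.~Fateev, C.~Kim, C.~Rim and B.~Yang, Nucl.\ Phys.\ B565 (2000) 611.

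\bibitem{BK02} H.~Babujian and M.~Karowski, J.\ Phys.\ A35 (2002) 9081.

\bibitem{DdV} C.~Destri and H.~J.~de~Vega, Nucl.\ Phys.\ B358 (1991) 251.

\end{thebibliography}

\end{document}
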